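# Exact shielding by two isotropic conductors

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every dimension $n\ge3$, two isotropic materials of finite, positive conductivity can be arranged into a shell that hides its contents exactly from all boundary measurements. Every solution of the conductivity equation is constant in the enclosed region. As consequences, uniqueness in Calderón's problem fails for two-valued conductivities in $W^{s,p}$ whenever $sp<1$, and there is a uniformly elliptic equation on $\mathbb R^n$ with no nonconstant entire solution.

## 1. Introduction

For a conductivity $a$ on a bounded Lipschitz domain $\Omega$, let $\Lambda_a$ be the Dirichlet-to-Neumann map of $\operatorname{div}(a\nabla u)=0$. A conductivity on $\Omega\setminus K$ *shields* $K$ if all its bounded, uniformly elliptic extensions to $K$ have the same Dirichlet-to-Neumann map. We settle the following question.

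> Can a region with nonempty interior be shielded exactly by a conductivity that is bounded above and below?

**Previous results.** The exact cloaks of Greenleaf, Lassas and Uhlmann [9] are anisotropic and degenerate. Their nonsingular regularizations, such as [10], hide the contents only approximately. In the plane some degeneracy is necessary, and Astala, Lassas and Päivärinta [2] studied how much.

Unique continuation rules out shielding. It holds for all uniformly elliptic conductivities when $n=2$ (see [1]), and for scalar $C^{0,1/2}$ conductivities in all dimensions (M. Liu [11]). For rough matrix coefficients in dimension three it can fail for an individual solution (Pliś [14], Miller [12]). This gives nonuniqueness with partial data [7].

For full data, OpenAI [13] recently constructed two distinct uniformly elliptic scalar conductivities in dimension three with the same Dirichlet-to-Neumann map. There all solutions have a common average on a nested family of shrinking tori, and the second conductivity is a specially chosen multiple of the first. Chen, Jiang, Liu and Tao [5] obtained such pairs for all $n\ge3$ in $W^{s,p}$ with $sp<1/2$. The range $1/2\le sp<1$ is among those left open in [5, Remark 1.3]. Neither result allows arbitrary contents in an open set, and neither gives two-valued conductivities.

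**Theorem 1.** *Let $n\ge3$ and $0<\sigma<1$. Let $G\subset\mathbb R^n$ be a bounded Lipschitz domain and $K\subset G$ a compact set with $G\setminus K$ connected. For every sufficiently large $\beta$ there is an open set $E\Subset G\setminus K$ with the following properties, where $\gamma=1+\beta1_E$.*

1. *Every weak solution $u\in H^1(G)$ of $\operatorname{div}(\gamma\nabla u)=0$ is constant on a fixed neighbourhood of $K$.*
2. *$1_E\in W^{s,p}(\mathbb R^n)$ whenever $0<s<1$, $1\le p<\infty$ and $sp\le\sigma$.*

**Corollary 2 (exact shielding).** *Let $\Omega\supset G$ be a bounded Lipschitz domain. Let $a_1,a_2$ be bounded, uniformly elliptic matrix conductivities that agree outside $K$ and equal $\gamma$ on $G\setminus K$. Then $\Lambda_{a_1}=\Lambda_{a_2}$.*

*Proof.* Let $a_0=a_1$ outside $K$ and $a_0=1$ on $K$. Every solution for $a_0$ has zero gradient on $K$. It is therefore a solution for $a_1$ and for $a_2$, with the same current. ∎

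**Corollary 3 (Calderón's problem).** *Let $n\ge3$, $0<s<1$, $p\ge1$ and $sp<1$. Every bounded Lipschitz domain carries a continuum of distinct two-valued conductivities in $W^{s,p}$, equal to $1$ near the boundary, with the same Dirichlet-to-Neumann map.*

*Proof.* Let $K$ be a closed ball, and add to $E$ any open ball inside $K$. ∎

This range is optimal for two-valued conductivities, since a nonconstant indicator function is never in $W^{s,p}$ when $sp\ge1$.

**Corollary 4.** *For $n\ge3$ there is a two-valued positive $\gamma$ on $\mathbb R^n$ such that every $H^1_{\rm loc}(\mathbb R^n)$ solution of $\operatorname{div}(\gamma\nabla u)=0$ is constant. No growth condition is imposed.*

*Proof.* Take $K$ and $G$ to be the balls of radii $1$ and $2$ about the origin, and use the set $\bigcup_{j\ge0}2^jE$. ∎

The theorem hides the contents of the shell. We do not claim that the shell itself has the boundary response of a homogeneous medium.

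**Method.** Deng, Liu and Uhlmann [8] base an approximate cloak on the idea that a thin tube around a curve is almost invisible to its surroundings. A similar effect in electrostatics hides our *wiring*. Such tubes can connect distant points while barely interacting with the medium in between. That thin fibres produce nonlocal energies is known in homogenization (Briane–Tchou [3], Camar-Eddine–Seppecher [4]). Section 2 proves the version we need.

The main work is to pass from approximation to exactness at a fixed contrast. We divide the shell into cells separated by thin walls, divide the walls into smaller cells, and continue. Sections 3–6 tune a nonlocal energy in each cell so that the cell interacts with everything else through boundedly many variables. The tuning uses a Combes–Thomas estimate [6] and a multicolour incomplete Cholesky factorization, as in Schäfer–Sullivan–Owhadi [15]. The response of a cell is then a finite matrix, and Brouwer's theorem lets wires reproduce it exactly (Section 7).

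## 2. Wires

Let $D\Subset D'$ be bounded connected open sets, with $D$ the interior of a finite union of cubes of some lattice. For a symmetric kernel $\kappa$ on $D\times D$ put
$$\mathcal K_\kappa(u)=\tfrac12\iint\kappa(y,y')\,(u(y)-u(y'))^2\,dy\,dy'.$$
For $u\in H^1(D')$ and $E\subset D$ define
$$I_\kappa(u)=\min_{w}\Big(\int_{D'}|\nabla w|^2+\mathcal K_\kappa(w)\Big),\qquad I_E(u)=\min_w\int_{D'}(1+\beta1_E)|\nabla w|^2,$$
where $w$ ranges over $u+H^1_0(D')$.

**Lemma 5.** *Let $0<\kappa_0<\kappa_1$ and $\varepsilon>0$. For every sufficiently large $\beta$, each symmetric kernel with $\kappa_0\le\kappa\le\kappa_1$ can be assigned an open set $E(\kappa)\Subset D$ such that*
$$|I_{E(\kappa)}(u)-I_\kappa(u)|\le\varepsilon I_\kappa(u)\qquad\text{for all }u\in H^1(D').$$
*The set $E(\kappa)$ is a finite union of fixed balls and of tubes around fixed arcs. The tube radii depend continuously on $\kappa\in L^\infty$ and stay in a compact subset of $(0,\infty)$.*

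*Proof.* Tile $D$ by cubes $q_i$ of small side $d$. Let $\omega_i$ be the concentric ball of radius $d^{1+1/n}$, and let $u_i$ be the mean of $u$ on $\omega_i$. Put
$$c_{ij}=\iint_{q_i\times q_j}\kappa,\qquad \mathcal S(u)=\sum_{i<j}c_{ij}(u_i-u_j)^2 .$$
Poincaré's inequality gives $\|u-\sum u_i1_{q_i}\|_{L^2(D)}^2\le Cd\|\nabla u\|_2^2$. Hence
$$|\mathcal K_\kappa(u)^{1/2}-\mathcal S(u)^{1/2}|\le Cd^{1/2}\|\nabla u\|_2. \tag{1}$$

Since $n\ge3$, we can join each pair $\omega_i,\omega_j$ by a smooth arc in $D$, with the arcs pairwise disjoint. Each arc ends inside its two balls, is radial in $2\omega_i$ and $2\omega_j$, and avoids the closures of the other doubled balls. Let $l_{ij}$ be its length outside $\omega_i\cup\omega_j$. Surround it by a tube whose normal discs have $(n-1)$-volume $c_{ij}l_{ij}/\beta$. Let $E$ be the union of the balls and tubes.

The tube radii are comparable to $r=\beta^{-1/(n-1)}$. Below, $o(1)$ refers to $\beta\to\infty$ with $d$ fixed, uniformly in $\kappa$ and $u$.

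*Lower bound for $I_E$.* Put $e=\beta\int_E|\nabla u|^2$. Take a normal disc of a tube lying in $\omega_i$ at depth comparable to $r$. By the Sobolev trace inequality, the mean of $u$ on this disc differs from $u_i$ by at most
$$C_dr^{1-n/2}\|\nabla u\|_{L^2(\omega_i)}\le C_dr^{1/2}e^{1/2}.$$
By Cauchy–Schwarz along the tube, $c_{ij}$ times the squared difference of the two disc means is at most $(1+o(1))\beta\int_{\rm tube}|\nabla u|^2$. The tubes are disjoint for large $\beta$, so $\mathcal S(u)\le(1+o(1))e$. With (1), this gives $I_\kappa\le(1+Cd^{1/2}+o(1))I_E$.

*Upper bound for $I_E$.* Let $u$ be a minimizer for $I_\kappa$, normalized by $\|\nabla u\|_{L^2(D')}=1$. It solves
$$-\Delta u+1_D\int_D\kappa(\cdot,y')(u-u(y'))\,dy'=0 .$$
After subtracting a constant, Poincaré's inequality and interior elliptic estimates give $|\nabla u|\le C$ on $D$. Using cutoffs in $3\omega_i$, change $u$ to a function $u'$ that equals $u_i$ on $2\omega_i$ and satisfies $\|\nabla(u'-u)\|_2^2\le Cd$.

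Near the arc $ij$, let $g_{ij}$ be constant on normal discs, equal to $u_i$ and $u_j$ along the parts of the arc in $\omega_i$ and $\omega_j$, and affine in arclength in between. A curve has zero capacity when $n\ge3$. So there are cutoffs $\chi_{ij}$, equal to $1$ on the tubes and with disjoint shrinking supports, such that $\|\chi_{ij}\|_{H^1}=o(1)$.

The function $u''=u'+\sum\chi_{ij}(g_{ij}-u')$ equals $u_i$ on $\omega_i$. It satisfies $\|\nabla(u''-u')\|_2=o(1)$ and $\beta\int_E|\nabla u''|^2=(1+o(1))\mathcal S(u)$. With (1), this gives $I_E\le(1+Cd^{1/2}+o(1))I_\kappa$.

Choose $d$ small and then $\beta$ large. ∎

## 3. An auxiliary network

From now on, distances in $\mathbb R^n$ are taken in the maximum norm, and $B(x,r)$ is the corresponding closed cube. Vectors and matrices indexed by finite sets carry the Euclidean and operator norms.

### 3.1. Cells

Choose a compact neighbourhood $K'\subset G$ of $K$, and a connected compact subset of $G\setminus K$ containing $\partial K'$. Let $S_0$ be the union of all closed cubes of a fine lattice that meet this connected set. These cubes are connected through common faces. Put
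$$O_{\rm in}=\operatorname{int}K'\setminus S_0,\qquad O_{\rm out}=G\setminus(K'\cup S_0).$$
After refining the lattice and dilating, $S_0$ is a union of unit lattice cubes, and
$$\operatorname{dist}(O_{\rm in},O_{\rm out})\ge1,\qquad \operatorname{dist}(S_0,K\cup\partial G)\ge1.$$

Constants $c,C$ depend only on $n$ and $S_0$. Let $1/\delta$ be a large even integer, and set
$$L=\delta^{-6},\qquad h_k=L^{-k}.$$
All smallness conditions on $\delta$ will depend only on $n$, $S_0$ and $\sigma$.

The only *cell of level $0$* is $S_0$. Given the cells of level $k$, let $\Sigma_k$ be the union of their boundaries, and put
$$V_{k+1}=\Sigma_k\cap4h_{k+1}\mathbb Z^n,\qquad S_{k+1}=\{\operatorname{dist}(\cdot,\Sigma_k)\le h_{k+1}\}.$$
The *cells of level $k+1$* are the sets $Q_x=S_{k+1}\cap B(x,2h_{k+1})$ for $x\in V_{k+1}$. We call the points $x$ *nodes*.

A point of $4h_{k+1}\mathbb Z^n$ at distance less than $4h_{k+1}$ from a face or cube of the $h_k$-lattice belongs to it. Hence these cells tile $S_{k+1}$, and $Q_x$ is a union of lattice boxes containing $B(x,h_{k+1})$. Up to translation and scaling there are finitely many cell shapes.

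For a cell $Q$ of level $k$ put $V_Q=V_{k+1}\cap Q\subset\partial Q$. Then
$$\#V_Q\le CL^{n-1},\qquad \#V_k\le(CL^{n-1})^k. \tag{2}$$

We need one connectivity property.

**(C)** *For $k\ge1$ and $y\in S_k$, the $h_k$-lattice cubes in $S_k$ that contain $y$ are connected through faces containing $y$.*

Indeed, $S_k$ is a union of boxes $\Gamma+[-h_k,h_k]^n$, where $\Gamma$ is a face of the $h_{k-1}$-lattice. Obtain $y^*$ from $y$ by rounding each coordinate that is within $h_k$ of $h_{k-1}\mathbb Z$. Every such box containing $y$ contains $B(y^*,h_k)$, and $y\in B(y^*,h_k)$. These boxes therefore share a lattice cube containing $y$. Property (C) is clear within each box.

### 3.2. Active zones and sensors

Let $Q$ have level $k$, and write $h=h_{k+1}$. Define
$$D_Q=\{y\in Q:\operatorname{dist}(y,\partial Q)>(1+\delta^2)h\}.$$
Define $D_Q'$ in the same way with $\delta^2/2$ in place of $\delta^2$. The pair $D_Q\Subset D_Q'$ satisfies the hypotheses of Section 2.

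The set $\bigcup_{j>k}S_j$ lies within $h+2h_{k+2}$ of $\Sigma_k$, so
$$\operatorname{dist}\Big(D_Q',\bigcup_{j>k}S_j\Big)\ge\delta^2h/4. \tag{3}$$
In particular, the sets $D_Q'$ of all levels are pairwise disjoint.

Define a weight $m_Q$ on $D_Q$. If $k\ge1$ and $Q=Q_x$, let $m_Q=\delta^{-4}h_k^{-2}$ on $B(x,(2-\delta)h_k)$ and $m_Q=\delta^{-2}h_k^{-2}$ elsewhere. If $k=0$, let $m_Q=\delta^{-2}$.

For each $x\in V_Q$, choose an $h_k$-lattice cube in $Q$ with a face in $\partial Q$ containing $x$. Translate $x$ to $0$, and permute and reflect coordinates, so that this cube contains $[0,4h]^n$ and the face lies in $\{y_1=0\}$. Put
$$P_{Q,x}=\big((1+\delta^2)h,(1+2\delta^2)h\big)\times\big(\tfrac54h,\tfrac74h\big)^{n-1},$$
$$P'_{Q,x}=\big((1-2\delta^2)h,(1-\delta^2)h\big)\times\big(\tfrac54h,\tfrac74h\big)^{n-1}.$$
The *sensors* $P_{Q,x}$ are disjoint subsets of $D_Q$. Also $P'_{Q,x}\subset D_{Q_x}\cap B(x,(2-\delta)h)$. Let $\pi_Qf\in\mathbb R^{V_Q}$ be the vector of means of $f$ over the sensors.

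A *control* for $Q$ is a symmetric matrix $F_Q$ on $\mathbb R^{V_Q}$ with
$$\|F_Q\|\le L^{-3n}h_k^{n-2}. \tag{4}$$
Given a control, put
$$J_Q(f)=\int_{D_Q}m_Qf^2+\langle F_Q\pi_Qf,\pi_Qf\rangle .$$

Dilate so that $h_k=1$. The second term is $\iint g(y,y')f(y)f(y')$, where $|g|\le C\delta^{-4}L^{-n}$. For small $\delta$ it follows that
$$\tfrac12\int m_Qf^2\le J_Q(f)\le\tfrac32\int m_Qf^2. \tag{5}$$
With $\tilde m=m_Q+\int g(\cdot,y')\,dy'$, minimizing a quadratic polynomial gives
$$\min_{\zeta\in\mathbb R}J_Q(f-\zeta)=\mathcal K_{\kappa_Q}(f),\qquad \kappa_Q=\frac{\tilde m\otimes\tilde m}{\int\tilde m}-g,\qquad c\le\kappa_Q\le\delta^{-C}. \tag{6}$$

### 3.3. The network of depth $N$

Fix $N\ge1$, and put $\hat S_k=\bigcup_{j=k}^NS_j$. The *regions* are:

- $R_Q=Q\setminus\hat S_{k+1}$, of level $k$, for each cell $Q$ of level $k<N$;
- $R_{\rm in}=O_{\rm in}\setminus\hat S_1$ and $R_{\rm out}=O_{\rm out}\setminus\hat S_1$, of level $-1$.

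They are open and partition $G\setminus S_N$. A region $R_Q$ of level $j$ has distance at least $h_{j+1}$ from $\partial Q$, and the other regions of level at most $j$ lie outside $Q$. Therefore
$$\text{distinct regions of level}<k\text{ have distance at least }h_k. \tag{7}$$

Let $\varphi(t)$ equal $1$ for $|t|\le2-\delta$, vanish for $|t|\ge2+\delta$, and be affine in between. For $x\in V_k$ put $\Phi_x(y)=\prod_i\varphi((y_i-x_i)/h_k)$. For $x\in V_N$ put
$$\Psi_x=\Phi_x\cdot\big(1-4\delta^{-2}h_N^{-1}\operatorname{dist}(\cdot,S_N)\big)_+ .$$
Then $\sum\Psi_x=1$ on $S_N$ and $|\nabla\Psi_x|\le C\delta^{-2}/h_N$. By (3), $\Psi_x$ vanishes on $D'_Q$ for every $Q$ of level less than $N$.

For each region $R$, let $X_R$ consist of the functions in $H^1(G)$ that vanish almost everywhere outside $R$. Give each cell $Q$ of level at most $N$ a real variable $\zeta_Q$, called its *hub*, with basis vector $e_Q$. For $Q=Q_x$ we also write $\zeta_x$ and $e_x$. Set
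$$X=\bigoplus_RX_R\oplus\bigoplus_Q\mathbb Re_Q .$$
For $v=(W,\zeta)\in X$, with $W=\sum_R W_R$, define its *potential* and *energy* by
$$U=W+\sum_{x\in V_N}\zeta_x\Psi_x,\qquad \mathcal E(v)=\int_G|\nabla U|^2+\sum_{\operatorname{level}Q<N}J_Q(U-\zeta_Q).$$
We use the same symbol for a quadratic form and its bilinear form.

The element $\mathbf1\in X$ with $U\equiv1$ and all hubs equal to $1$ spans the kernel of $\mathcal E$. For $x\in V_N$ we have $U=\zeta_x$ on $Q_x\cap B(x,(2-\delta)h_N)$. Together with (5), this shows that $\mathcal E$ is coercive modulo $\mathbf 1$.

The *site* of $R_Q$ is $X_{R_Q}\oplus\mathbb Re_Q$. The sites of $R_{\rm in}$ and $R_{\rm out}$ are their function spaces $X_{\rm in}$ and $X_{\rm out}$. Since $U=W_{R_Q}$ on $D_Q'$, the term $J_Q$ depends only on the site of $R_Q$.

To *eliminate* a summand means to minimize over it, that is, to take a Schur complement. Two summands are *coupled* if the bilinear form does not vanish between them. Eliminating a summand changes the form only on the summands coupled to it.

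Let $Y_k$ be the sum of the spaces $X_R$ of level at least $k$ and the hubs of level greater than $k$. Let $\mathcal E_k$ be obtained from $\mathcal E$ by eliminating $Y_k$. It is a form on the sites of level less than $k$ and the hubs of level $k$.

**Proposition 6.** *If $\delta$ is small, then for every $N$ the controls can be chosen so that the following holds for $0\le k\le N$.*

$(P_k)$ *In $\mathcal E_k$, distinct sites are not coupled. For $k\ge1$ and $x,y\in V_k$, the hub $e_x$ is coupled to the site of $R$ only if $\operatorname{dist}(x,R)\le3h_k$, and to $e_y$ only if $|x-y|\le5h_k$.*

Property $(P_k)$ depends only on controls of level at least $k$, because each coarser control acts within one site. Since $Y_N=0$, property $(P_N)$ follows from the supports of the $\Psi_x$. We proceed by downward induction.

## 4. Two estimates

In Sections 4–6, fix $k<N$ and controls of level greater than $k$ for which $(P_{k+1})$ holds. Dilate so that $h_k=1$, and write $h=h_{k+1}=\delta^6$ and $V=V_{k+1}$. We write $z\in\mathbb R^V$ for the hubs of level $k+1$. All constants are independent of $k$, $N$ and the controls.

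### 4.1. Exponential decay

Set the controls of level $k$ to zero. For $V'\subset V$, restrict $\mathcal E$ to $Y_k$ and eliminate everything except the hubs indexed by $V'$. Call the resulting matrix $H^{V'}$, and put $H=H^V$.

**Lemma 7.** *We have $\|H\|+\|H^{-1}\|\le\delta^{-C}$. For every $V'\subset V$,*
$$|H^{V'}_{xy}|\le\delta^{-C}e^{-c|x-y|/\delta}.$$

*Proof.* For $v\in Y_k$ write $\|v\|^2=\mathcal E(v)$, and extend $U$ by zero to $\mathbb R^n$. Let $\mathcal N$ be the $3h$-neighbourhood of the hyperplanes of the unit lattice. Outside $\mathcal N$, the function $U$ is supported in the sets $D_Q$ of level $k$. There $\zeta_Q=0$ and $m_Q\ge\delta^{-2}$.

The one-dimensional Sobolev inequality gives $\int_{\mathcal N}U^2\le Ch\int(U^2+|\nabla U|^2)$. Consequently
$$\|U\|_2\le C\delta\|v\|,\qquad \|U\|_{L^2(\mathcal N)}\le C\delta^3\|v\|. \tag{8}$$
Comparing $z_x$ with $U$ on $B(x,h/2)$ gives $h^n\|z\|^2\le C\|v\|^2$. Directly from the definition, $\mathcal E(\sum z_xe_x)\le\delta^{-C}\|z\|^2$. This proves the bounds on $H^{\pm1}$.

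Let $\phi$ be Lipschitz with constant $\lambda\le1/\delta$. Define $e^\phi v\in Y_k$ by multiplying $W$ by $e^\phi$ and each hub $\zeta_x$ by $e^{\phi(x)}$. Its potential is
$$U^\phi=e^\phi\Big(U+\sum_{x\in V_N}(e^{\phi(x)-\phi}-1)\zeta_x\Psi_x\Big).$$
Put $Z=\sum_{x\in V_N}|\zeta_x|1_{B(x,3h_N)}$. Then $\|Z\|_2\le C\|U\|_{L^2(\mathcal N)}$, and
$$|e^{-\phi}\nabla U^\phi-\nabla U|\le C\lambda(|U|+\delta^{-2}Z).$$
If $Q=Q_x$ has level strictly between $k$ and $N$, then $D_Q\subset\mathcal N$, and on $D_Q$
$$m_Q^{1/2}\,\big|(e^{-\phi(x)}U^\phi-\zeta_x)-(U-\zeta_x)\big|\le C\lambda\delta^{-2}|U|.$$

Put $\mathcal E^\phi(v,w)=\mathcal E(e^\phi v,e^{-\phi}w)$. The terms $J_Q$ of level $k$ are unchanged by this conjugation, and the coarser ones vanish on $Y_k$. By (5), (8) and the last two estimates,
$$|\mathcal E^\phi(v,w)-\mathcal E(v,w)|\le C\lambda\delta\|v\|\|w\|\le\tfrac12\|v\|\|w\|,$$
provided $\lambda=c/\delta$ with $c$ small.

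Write $Y_k=\mathbb R^{V'}\oplus Y'$. Let $v_y\in e_y+Y'$ be $\mathcal E$-orthogonal to $Y'$, and take $\phi=-\lambda|\cdot-y|$. Then $v=e^{-\phi}v_y$ lies in $e_y+Y'$ and satisfies $\mathcal E^\phi(v,Y')=0$. Thus $\frac12\|v\|^2\le\mathcal E^\phi(v,e_y)$, and so $\|v\|\le3\|e_y\|$. Finally,
$$H^{V'}_{xy}=\mathcal E(v_y,e_x)=e^{\phi(x)}\mathcal E^\phi(v,e_x),$$
which gives the decay. ∎

### 4.2. The sensors determine the hubs

Let $Q$ have level $k$ and any control satisfying (4). By $(P_{k+1})$, its site is coupled in $\mathcal E_{k+1}$ only to hubs in $V_Q$.

Let $b_Q(W,z)$ be the restriction of $\mathcal E_{k+1}-J_Q$ to $X_{R_Q}\oplus\mathbb R^{V_Q}$. It depends only on the finer controls. Potentials of elements of $Y_{k+1}\oplus\mathbb R^{V}$ vanish on $D_Q'$. Hence
$$b_Q(W,z)=\int_{D_Q'}|\nabla W|^2+b_Q'(W,z), \tag{9}$$
where $b_Q'\ge0$ is unchanged when an element of $H_0^1(D_Q')$ is added to $W$.

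**Lemma 8.** *Given $z\in\mathbb R^{V_Q}$, minimize $b_Q(W,z)+J_Q(W-\zeta_Q)$ over $W$, either with $\zeta_Q=0$ or with $\zeta_Q$ also free. In both cases the minimizer satisfies*
$$\|\pi_QW-z\|\le C\delta^{1/2}\|z\|.$$

*Proof.* Extend $z$ by zero to $V$. Let $v\in X$ be any element whose hubs of level $k+1$ are $z$. Compare the means of $U$ on $P_{Q,x}$ and $P'_{Q,x}$ by integrating in the normal direction. Compare the latter mean with $z_x$ using $m_{Q_x}=\delta^{-4}h^{-2}$; if $k+1=N$, the two are equal. This gives
$$\|\pi_QU-z\|^2\le C\delta^2h^{2-n}\mathcal E(v). \tag{10}$$

We construct such a $v$, with all hubs of level at most $k$ equal to zero, and with
$$\mathcal E(v)\le C\delta^{-1}h^{n-2}\|z\|^2. \tag{11}$$
Put $\phi=\sum z_x\Phi_x$, and give each hub $\zeta_y$ of level greater than $k$ the value $\phi(y)$. If $k+1=N$, take $U=\phi$. Otherwise take
$$U=\phi+\sum_{y\in V_N}(\phi(y)-\phi)\Psi_y .$$

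Let $g=\sum|z_x|1_{B(x,3h)}$, so that $\int g^2\le Ch^n\|z\|^2$. The local Lipschitz constant of $\phi$ is at most $Cg/(\delta h)$. Using (5), we bound the energy density in three parts. Relative volumes are taken in the cubes $B(x,3h)$.

- The gradient of $\phi$ and the terms $J$ of level $k+1$ contribute at most $C\delta^{-2}h^{-2}g^2$, on a set of relative volume $C\delta$. Here we use that $\phi=z_x$ on $B(x,(2-\delta)h)$.
- The gradient of $U-\phi$ and the terms $J$ of level at least $k+2$ contribute at most $C\delta^{-6}h^{-2}g^2$. They are supported within $3h_{k+2}$ of $\Sigma_{k+1}$, a set of relative volume $C\delta^6$.
- The terms $J$ of level at most $k$ contribute at most $C\delta^{-4}g^2$.

This proves (11). Now minimize $\mathcal E$ over $v+X_{R_Q}+Y_{k+1}$, and also over $\zeta_Q$ in the second case. By $(P_{k+1})$, the $R_Q$-component of the minimizer is the function $W$ in the statement. Apply (10) and (11). ∎

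## 5. Making an inverse exactly local

A matrix on $\mathbb R^V$ has *range* $r$ if its $(x,y)$ entry vanishes for $|x-y|>r$. A pair $(x,y)$ is *admissible* if $x,y\in V_Q$ for some cell $Q$ of level $k$. A matrix or quadratic form is admissible if all its nonzero entries are at admissible pairs.

A quantity is *negligible* if its norm is at most $\exp(-c\delta^{-1/2})$. For small $\delta$, this property survives multiplication by $\delta^{-C}$, with a smaller $c$.

By $(P_{k+1})$,
$$H_{xy}\ne0\quad\Longrightarrow\quad(x,y)\text{ is admissible or }|x-y|\le5h. \tag{12}$$

**Lemma 9.** *There is a negligible, admissible, symmetric matrix $\Delta$ such that $(H+\Delta)^{-1}$ has range $1/4$.*

*Proof.* **Step 1: a local factorization.** Put $r=\delta^{1/2}$. Partition $\mathbb R^n$ into half-open lattice cubes of side $r$, and colour them with $2^n$ colours by parity. Let $H^{(j)}=H^{V'}$, where $V'$ is the set of nodes of colour at least $j$.

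Block Gaussian elimination by colours gives $H=\mathsf L\mathsf D\mathsf L^T$. Here $\mathsf D$ is block diagonal, $\mathsf L$ is block unit lower triangular, and
$$\mathsf D_j=H^{(j)}_{jj},\qquad \mathsf L_{ij}=H^{(j)}_{ij}\mathsf D_j^{-1}\quad(i>j).$$

In $\mathsf D_j$, delete the entries between different cubes. This preserves its spectral bounds. In $H^{(j)}_{ij}$, delete the entries at distance greater than $r$. By Lemma 7 and Schur's test, these changes are negligible.

Let $\tilde{\mathsf D}$ and $\tilde{\mathsf L}$ be given by the same formulas using the truncated blocks, and put $A=\tilde{\mathsf D}^{1/2}\tilde{\mathsf L}^T$. Since $(\tilde{\mathsf L}-I)^{2^n}=0$, both $A$ and $A^{-1}$ have norm at most $\delta^{-C}$ and range $r_1/2$, where $r_1=Cr$. Moreover $A^TA-H$ is negligible.

If $k=0$, every pair is admissible and we are done. Assume $k\ge1$.

**Step 2: the inadmissible entries.** Let $\Pi$ be the union of the $(n-2)$-dimensional faces of the unit lattice. If a node is farther than $r_1$ from $\Pi$, then all nodes within $r_1$ of it lie on the same unit face.

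By (12), a nonzero inadmissible entry $(x,y)$ of $H-A^TA$ therefore has $|x-y|\le r_1$, with both nodes within $r_1$ of $\Pi$. Group these entries according to $x$ and a unit lattice cube $q'\subset S_k$ containing $y$. The inadmissible part of the quadratic form of $H-A^TA$ becomes a sum of terms
$$z_x\psi(z), \tag{13}$$
with at most $2^n$ terms for each $x$. Each $\psi$ is a linear form in nodes of $q'$ within $r_1$ of both $x$ and $\Pi$. Their norms have a common negligible bound $\nu>0$.

Fix one term, and a unit lattice cube $q\subset S_k$ containing $x$. There is a point of $q\cap q'$ within $r_1$ of $x$. By (C), we find cells $Q^0\supset q,\ Q^1,\dots,Q^m\supset q'$ and unit faces $\Gamma_i\subset Q^{i-1}\cap Q^i\cap\Sigma_k$ through that point, with $1\le m\le2^n$.

Put $\rho=\delta^{1/4}$. For each $i$ choose a *relay* $a_i\in V\cap\Gamma_i$ with
$$|a_i-x|\le\rho,\qquad \operatorname{dist}(a_i,\Pi)>2r_1 .$$
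A greedy choice makes all relays of all terms distinct. Indeed, each choice has at least $c\rho^{n-1}h^{1-n}$ candidates. The competing choices come from nodes within $2\rho$ of $x$ and within $r_1$ of $\Pi$. There are at most $Cr_1\rho^{n-2}h^{1-n}$ of them, and $r_1\ll\rho$.

**Step 3: routing through the relays.** Use the coordinates $w=Az$. For the term (13), write $w_i=w_{a_i}$ and $\mathbf w=(w_1,\dots,w_m)$. Each $w_i$ depends only on nodes of $\Gamma_i$. Conversely, $z_x$ and $\psi(z)$, expressed in terms of $w$, involve no relay coordinate of any term.

Put $\eta=\nu^{1/(2^n+2)}$, which is negligible. Let $\Theta$ be the $m\times m$ tridiagonal matrix with diagonal entries $1$ and adjacent entries $\eta$. Then
$$(\Theta^{-1})_{1m}=(-\eta)^{m-1}/\det\Theta .$$
Put $\mu=(2\eta^2(\Theta^{-1})_{1m})^{-1}$, so that $\|\mu\psi\|\le C\eta$. With $\mathbf e_i$ the standard basis of $\mathbb R^m$, define
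$$\mathbf w'=\Theta^{1/2}\Big(\mathbf w+\eta\Theta^{-1}\big(z_x\mathbf e_1+\mu\psi(z)\mathbf e_m\big)\Big).$$
Expanding the square gives
$$\begin{aligned}\|\mathbf w'\|^2=\|\mathbf w\|^2+z_x\psi&+2\eta\Big(z_xw_1+\sum_{i<m}w_iw_{i+1}+\mu w_m\psi\Big)\\&+\eta^2\big((\Theta^{-1})_{11}z_x^2+(\Theta^{-1})_{mm}\mu^2\psi^2\big).\end{aligned}$$
Every term after $z_x\psi$ is negligible. Each is also admissible, since it involves the nodes of only one of the cells $Q^i$.

Make this substitution for all terms (13) at once, and leave the other coordinates of $w$ unchanged. Write the result as $w'=A'z$. The terms $z_x\psi$ cancel the inadmissible part of $A^TA-H$, so $\Delta=A'^TA'-H$ is admissible. The added terms have range $C\rho$, and at most $\delta^{-C}$ of them involve any one node. Hence $\Delta$ is negligible.

The forms $z_x$ and $\psi$ depend only on unchanged coordinates. So the substitution has the inverse
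$$\mathbf w=\Theta^{-1/2}\mathbf w'-\eta\Theta^{-1}(z_x\mathbf e_1+\mu\psi\mathbf e_m),$$
which has range $C\rho$. Thus $(H+\Delta)^{-1}=A'^{-1}A'^{-T}$ has range $C\rho<1/4$. ∎

## 6. Proof of Proposition 6

We use the following form of the Woodbury identity. Let $a(W,z)$ be a quadratic form that is coercive in $W$, with minimizer $W(z)$. Let $\pi$ be a bounded linear map into a Euclidean space. Put $Tz=\pi W(z)$ and $\mathsf G=\pi\pi^*$, where the adjoint is taken with respect to $a(\cdot,0)$. If $F$ is symmetric and $\|F\|\|\mathsf G\|<1$, then adding $\langle F\pi W,\pi W\rangle$ to $a$ changes the matrix of $\min_Wa$ by
$$T^TF(I+\mathsf GF)^{-1}T. \tag{14}$$
Indeed, the new minimizer satisfies $\pi W=(I+\mathsf GF)^{-1}Tz$.

Split the matrix of Lemma 9 as $\Delta=\sum_Q\Delta_Q$, with $\Delta_Q$ symmetric and supported on $V_Q\times V_Q$, by assigning each unordered pair to one cell. By (2), each $\Delta_Q$ is negligible.

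Apply (14) to $a=b_Q+\int m_QW^2$ and $\pi=\pi_Q$. We have $\|\mathsf G\|\le\delta^{-C}$, and $\|T-I\|\le1/2$ by Lemma 8. Put
$$\Xi=T^{-T}\Delta_QT^{-1},\qquad F_Q=\Xi(I-\mathsf G\Xi)^{-1}.$$
This matrix is symmetric and negligible, so it satisfies (4). With this choice, (14) equals $\Delta_Q$.

Now compute $\mathcal E_k$ from $\mathcal E_{k+1}$ in two steps. First eliminate the spaces $X_{R_Q}$ of level $k$. The $z$-block becomes $H+\Delta$. The sites of level less than $k$ and the hubs of level $k$ remain mutually uncoupled. The site of $R$ is coupled only to nodes within $3h$ of $R$, and $e_Q$ only to nodes in $Q$.

Next eliminate $z$. Since $(H+\Delta)^{-1}$ has range $1/4$, two remaining sites or hubs become coupled only if the corresponding regions or cells have distance at most $1/4+6h<1/2$. By (7) and the inclusion $Q_x\subset B(x,2)$, this proves $(P_k)$. ∎

## 7. Exact realization by wires

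Fix $\delta$ so small that the preceding results hold and $CL^{\sigma-1}<1$, where $C$ is the constant in (2). For each $N$, fix the controls given by Proposition 6.

**Proposition 10.** *There is $\beta_0$, independent of $N$, with the following property. For $\beta\ge\beta_0$ there are sets $E_Q\subset D_Q$, each a scaled set from Lemma 5, such that the forms*
$$\mathcal E\qquad\text{and}\qquad\int_G\gamma_N|\nabla U|^2,\quad \gamma_N=1+\beta\sum_{\operatorname{level}Q<N}1_{E_Q},$$
*have the same Schur complement on $X_{\rm in}\oplus X_{\rm out}$. The second form is taken on $\bigoplus_RX_R\oplus\mathbb R^{V_N}$.*

*Proof.* **One cell.** Let $Q$ have level $k<N$, and dilate so that $h_k=1$. Let $\mathcal T$ be the space of symmetric matrices on $\mathbb R^{V_Q}$ that annihilate constant vectors. For $t\in\mathcal T$ put
$$\kappa^t=\kappa_Q-\sum_{x,y}t_{xy}\frac{1_{P_{Q,x}}\otimes1_{P_{Q,y}}}{|P_{Q,x}||P_{Q,y}|}.$$
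Then $\mathcal K_{\kappa^t}(W)=\mathcal K_{\kappa_Q}(W)+\langle t\pi_QW,\pi_QW\rangle$. By (6), these kernels have uniform positive lower and upper bounds for $\|t\|\le\tau$, if $\tau$ is small.

Let $M_t$ and $M_t^\beta$ be the matrices of the forms
$$\min_W\big[b_Q(W,z)+\mathcal K_{\kappa^t}(W)\big],\qquad \min_W\Big[b_Q(W,z)+\beta\int_{E(\kappa^t)}|\nabla W|^2\Big].$$
We claim that $M^\beta_t=M_0$ for some $t$. Below, $C_\delta$ is independent of $Q$ and $N$.

Let $\hat Tz=\pi_QW$, where $W$ is the minimizer defining $M_0$. By (6) and Lemma 8, $\|\hat T-I\|\le1/2$. Apply (14), taking for $\pi$ the map $\pi_Q$ followed by the projection orthogonal to constants. By (6), $\|\mathsf G\|\le C_\delta$. Therefore
$$\|M_t-M_0-\hat T^Tt\hat T\|\le C_\delta\|t\|^2 .$$
Testing with $W=0$ gives $\|M_t\|\le C_\delta$. By (9) and Lemma 5,
$$\|M_t^\beta-M_t\|\le C_\delta\varepsilon .$$

When $z=(1,\dots,1)$, the $R_Q$-component of $\mathbf1$ is the minimizer in all these problems. This follows from $(P_{k+1})$, the identity $\mathcal E(\mathbf1,\cdot)=0$, and the fact that this component equals $1$ on $D_Q'$. Consequently $\hat T$ fixes constant vectors, and $M^\beta_t-M_0$ annihilates them. So
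$$f(t)=\hat T^{-T}(M_t^\beta-M_0)\hat T^{-1}$$
maps the ball $\|t\|\le\tau$ of $\mathcal T$ into $\mathcal T$, and
$$\|f(t)-t\|\le C_\delta(\tau^2+\varepsilon).$$

The map $f$ is continuous. Indeed, the radii depend continuously on $t$, and the minimizers converge strongly under bounded almost-everywhere convergence of the coefficient.

Choose $\tau$, and then $\varepsilon$, so that $C_\delta(\tau^2+\varepsilon)\le\tau$. Brouwer's theorem applied to $t\mapsto t-f(t)$ gives a zero of $f$. Let $E_Q=E(\kappa^t)$ for this $t$. There are finitely many cell shapes, and the kernel bounds and $\varepsilon$ are uniform. So one $\beta_0$ serves all $Q$ and $N$.

**All cells.** For $k=0,1,\dots,N-1$, in this order, replace each $J_Q$ of level $k$ by $\beta\int_{E_Q}|\nabla U|^2$ and discard $\zeta_Q$.

At step $k$ the finer terms are still unchanged, and each earlier replacement acts within a single site. So after eliminating $Y_{k+1}$, property $(P_{k+1})$ still holds and the forms $b_Q$ are the ones used above. The sites of level $k$ can then be eliminated separately.

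Since $M_t^\beta=M_0$ for each of them, the resulting form on the remaining variables is the same before and after step $k$. In particular, no step changes the Schur complement on $X_{\rm in}\oplus X_{\rm out}$. ∎

## 8. Proof of Theorem 1

Fix $\beta\ge\beta_0$. For each cell $Q$, the set $E_Q$ depends on $N$ only through finitely many radii in a compact interval. Along a diagonal subsequence all radii converge. Let $E$ be the union of the limiting open sets. It lies in $S_0$, so $E\Subset G\setminus K$.

By (2), the cells of level at least $k$ have total volume at most $C\sum_{j\ge k}(C/L)^j$, which tends to zero. Hence $\gamma_N\to\gamma=1+\beta1_E$ in $L^1$, with $1\le\gamma_N\le1+\beta$.

Let $\mathcal V_N\subset H^1(G)$ be the closed space of potentials at depth $N$. If $f$ is Lipschitz on $\overline G$, then
$$f_N=f+\sum_{x\in V_N}(f(x)-f)\Psi_x$$
belongs to $\mathcal V_N$ and equals $f$ near $\partial G$. The correction has uniformly bounded gradient, and by (2) its support has volume tending to zero. So $f_N\to f$ in $H^1$.

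Let $U_N$ minimize $\int\gamma_N|\nabla U|^2$ among the $U\in\mathcal V_N$ with trace $f$. Comparison with $f_N$ bounds $U_N$ in $H^1$. Testing with the approximations $\psi_N$ of $\psi\in C_c^\infty(G)$ shows that every weak limit solves the equation for $\gamma$. Thus $U_N$ converges weakly to the solution $u$ with trace $f$.

The boundary condition involves only $X_{\rm out}$. By Proposition 10, the $X_{\rm in}$-component $W_{\rm in}$ of $U_N$ equals that of the minimizer of $\mathcal E$ with trace $f$. Let $\zeta$ be the level-$0$ hub of that minimizer.

By $(P_0)$, the spaces $X_{\rm in}$ and $X_{\rm out}$ are uncoupled in $\mathcal E_0$. So $W_{\rm in}$ is the unique solution of
$$\mathcal E_0(W_{\rm in}+\zeta e_{S_0},\,w)=0\qquad\text{for all }w\in X_{\rm in}.$$
The $X_{\rm in}$-component of $\zeta\mathbf1$ solves the same equation. Hence $U_N=\zeta$ on
$$O=\{y\in O_{\rm in}:\operatorname{dist}(y,S_0)>1/2\},$$
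which is a fixed neighbourhood of $K$.

The functions constant on $O$ form a closed subspace of $H^1(G)$, so $u$ is constant on $O$. Lipschitz traces are dense in $H^{1/2}(\partial G)$, and solutions depend continuously on their traces. This proves assertion 1.

For assertion 2, consider
$$\operatorname{Per}_\sigma(E)=\iint\frac{|1_E(y)-1_E(y')|}{|y-y'|^{n+\sigma}}\,dy\,dy'.$$
This quantity is countably subadditive and homogeneous of degree $n-\sigma$ under dilation. After rescaling, the sets $E_Q$ have uniformly bounded volume and perimeter, and hence uniformly bounded $\operatorname{Per}_\sigma$. By (2),
$$\operatorname{Per}_\sigma(E)\le C_{\delta,\beta}\sum_{k\ge0}(CL^{n-1})^kL^{-k(n-\sigma)}=C_{\delta,\beta}\sum_{k\ge0}(CL^{\sigma-1})^k<\infty .$$
Finally, $[1_E]_{W^{s,p}}^p$ is comparable to $\operatorname{Per}_{sp}(E)$. Since $E$ is bounded, this is finite whenever $sp\le\sigma$. ∎
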